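# Perfect Sampling and Estimation for Every Weight Function in Turnstile Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\ge0$ be any even function on the integers with $G(0)=0$. We characterize, up to polylogarithmic factors, the space needed to sample a coordinate $i$ of a turnstile stream perfectly, with probability proportional to $G(x_i)$. Up to a polynomial change in the range of the entries, the answer is $\min\{n,K\}$, where $K$ is the best constant in
$$|G(z+h)+G(z-h)-2G(z)|\le K\,\big(G(h)+G(z)/n\big).$$
The sampler has polylogarithmic worst-case update time and uses no random oracle. Its sketch depends on $G$ only through its size. We also characterize approximate sampling and the estimation of $\sum_iG(x_i)$, in one pass and in several, for every such $G$. This settles the case of nearly periodic functions left open by Braverman, Chestnut, Woodruff and Yang. It also shows that perfect sampling can need exponentially more space than approximate sampling.

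## 1. Introduction

### Model

A turnstile stream changes a vector $x\in\mathbb Z^n$ by updates $x_i\leftarrow x_i+\Delta$ with $|\Delta|\le M$. The final vector lies in $[-M,M]^n$, where $n,M\ge2$. Put $\lambda=\log_2(nM)$. The notation $\tilde O$ hides factors $\lambda^{O(1)}$ that do not depend on $G$.

A *weight function* is any even $G:\mathbb Z\to[0,\infty)$ with $G(0)=0$. We exclude the trivial case that $G$ vanishes on $[-M,M]$. Write $F=\sum_iG(x_i)$.

- An *$\varepsilon$-estimator* outputs $(1\pm\varepsilon)F$ with probability at least $2/3$.
- An *$\varepsilon$-sampler*, when $F>0$, fails with probability at most $1/2$. Conditioned on not failing, it outputs $i$ with probability $(1\pm\varepsilon)G(x_i)/F\pm n^{-C}$. It is *perfect* if $\varepsilon=0$.

Our upper bounds hold for every constant $C$ and count the random seed as space. As in [BCWY], decoding has oracle access to $G$. It uses $\tilde O(1)$ additional registers for arithmetic on values of $G$. Our lower bounds hold for $C=1$, allow a free random oracle, and use streams of $O(n)$ updates.

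### Best previous results

**Perfect sampling.** For $G(z)=|z|^p$, Jayaram and Woodruff [JW] gave perfect samplers with $O(\log^2n\,(\log\log n)^2)$ bits for $p<2$ and $O(\log^3n)$ bits for $p=2$. Swartworth, Woodruff and Zhou [SWZ] obtained polylogarithmic update time in essentially this space for $p<2$. Woodruff and Zhou [WZ] did so, in expectation, for $p=2$.

Woodruff, Xie and Zhou [WXZ] handled $p>2$ in $\tilde O(n^{1-2/p})$ bits. They also handled positive combinations of powers, $\log(1+|z|)$ and $\min(|z|^p,T)$. Broader classes, such as M-estimators [JWZ] and Laplace exponents of subordinators [PW1], were known for insertion-only streams. To my knowledge, no characterization was known for turnstile streams, even for monotone $G$.

**Estimation.** Alon, Matias and Szegedy [AMS] asked which functions of the frequencies can be estimated in small space. For the sums $F$, this was answered for increasing $G$ in [BO] and for decreasing $G$ in [BC]. Braverman, Chestnut, Woodruff and Yang [BCWY] proved one-pass and multi-pass zero-one laws for all $G$ outside a class of *nearly periodic* functions, which they left open. Later Fourier-analytic sketches [W, PW2] cover further functions but give no characterization.

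### New results

Write $\Delta_h^2f(z)=f(z+h)+f(z-h)-2f(z)$. Let $K(n,M)\in[1,\infty]$ be the least $K\ge 1$ such that
$$|\Delta_h^2G(z)|\le K\big(G(h)+G(z)/n\big)\qquad\text{whenever }|z|+|h|\le M.\tag{1}$$

**Theorem 1 (perfect sampling).** For every weight function:

- every one-pass perfect sampler uses $\Omega(\min\{n,K(n,M)\}/\log n)$ bits;
- there is a one-pass perfect sampler with $\tilde O(\min\{n,K(n,6nM)\})$ bits and $\tilde O(1)$ worst-case update time.

For $W>0$ define a path length on $\mathbb Z$ by
$$d_W(z)=\min\Big\{\sum_j\sqrt{G(h_j)/W+1/n}\ :\ \sum_jh_j=z,\ |h_j|\le M\Big\}.$$
It is even and subadditive in $z$, vanishes at $0$, and is nonincreasing in $W$. Define
$$\kappa_\varepsilon(n,M)=\max_{\substack{|u|,|v|\le M\\ G(v)<(1-\varepsilon)G(u)}}d_{G(u)}(u-v)^{-2},\qquad \kappa_*(n,M)=\max_{\substack{|u|\le M\\G(u)>0}}d_{G(u)}(u)^{-2}.$$
Both lie in $[1/2,n]$.

**Theorem 2 (one-pass approximation).** For every weight function and $0<\varepsilon\le1/4$:

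- every one-pass $(\varepsilon/10)$-estimator or $(\varepsilon/10)$-sampler uses $\Omega(\varepsilon^2\kappa_\varepsilon(n,M))$ bits;
- there are a one-pass $4\varepsilon$-sampler with $\tilde O(\kappa_\varepsilon(n,nM))$ bits and a one-pass $4\varepsilon$-estimator with $\tilde O(\varepsilon^{-2}\kappa_\varepsilon(n,nM))$ bits.

**Theorem 3 (several passes).** For every weight function:

- every $q$-pass $(1/40)$-estimator or $(1/40)$-sampler uses $\Omega(\kappa_*(n,M)/q)$ bits;
- two passes suffice for a perfect sampler with $\tilde O(\kappa_*(n,M))$ bits, and for an $\varepsilon$-estimator with $\tilde O(\varepsilon^{-2}\kappa_*(n,M))$ bits.

The one-pass upper and lower bounds refer to the ranges $O(nM)$ and $M$ respectively. This difference disappears from the following laws. Call a task *tractable* if it can be solved for all $n,M$ in $\mathrm{poly}(\lambda)$ bits, or in $\mathrm{poly}(\lambda/\varepsilon)$ bits when it has an accuracy parameter.

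**Corollary 4 (zero-one laws).**

(a) Suppose the nonzero values of $G(z)$ lie between $(2+|z|)^{-O(1)}$ and $(2+|z|)^{O(1)}$. One-pass perfect sampling is tractable if and only if
$$|\Delta^2_hG(z)|\le\mathrm{polylog}(2+|z|+|h|)\,G(h)\quad\text{for all }z,h.$$

(b) For any $G$, one-pass estimation is tractable if and only if
$$G(u)\le\mathrm{poly}(\varepsilon^{-1}\log M)\Big(\sum_j\sqrt{G(h_j)}\Big)^2$$
whenever $u-v=\sum_jh_j$, $G(v)<(1-\varepsilon)G(u)$ and $u,v,h_j\in[-M,M]$.

(c) For any $G$, estimation in $O(1)$ passes is tractable if and only if
$$G(u)\le\mathrm{polylog}(M)\Big(\sum_j\sqrt{G(h_j)}\Big)^2$$
whenever $u=\sum_jh_j$ and $u,h_j\in[-M,M]$.

Section 7 derives the following cases of Theorem 1, for polynomially bounded $M$ that is large enough.

| Weight function | Space for one-pass perfect sampling |
|---|---|
| Any subadditive $G$, including every concave increasing function of $\lvert z\rvert$ | $\tilde O(1)$ |
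| Any symmetric Lévy–Khintchine exponent | $\tilde O(1)$ |
| Huber and Tukey losses, with any threshold | $\tilde O(1)$ |
| $\lvert z\rvert^p$, $p>2$ | $\tilde\Theta(n^{1-2/p})$ |
| $\min(\lvert z\rvert^p,T)$, $p>1$, $T^{1/p}\in\mathbb N$ | $\tilde\Theta(\min\{n,T\}^{1-1/p})$ |

For $L_p$ sampling, [JW] showed that perfection costs essentially nothing. This fails in general. For square $n$, the function $\min(z^2,n)$ has $\varepsilon$-samplers with $\tilde O(\varepsilon^{-2})$ bits, but its perfect samplers need $\tilde\Theta(\sqrt n)$ bits.

I have not optimized the powers of $\lambda$ or $\varepsilon$. For $|z|^p$ with $p\le2$, the specialized samplers above have smaller logarithmic factors.

### Ideas

The sketch is CountSketch [CCF] on nested subsamples, as in Indyk and Woodruff [IW]. For a non-monotone $G$, the noise in a counter may be numerically huge. Section 2 shows that it is nevertheless small in the geometry defined by $G$. The reason is that a sum of bounded integers has only logarithmic entropy.

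To remove the bias, we telescope over the subsampling levels, in the spirit of Rhee and Glynn [RG]. Three independent readings cancel the first-order error of each term, which leaves only second differences. Smooth thresholds then make each term nonnegative, so it can serve as a probability.

## 2. Three inequalities

The first is a discrete form of Glaeser's inequality [Gl].

**Lemma 5.** Let $g_0,\dots,g_m\ge0$, $g_1\le g_0$ and $b\ge0$. Suppose $g_{j+1}-2g_j+g_{j-1}\le b$ whenever $0<j<m$ and $g_j\le g_0$. Then $(g_0-g_1)^2\le2g_0\max\{b,g_0/m\}$.

*Proof.* By continuity assume $b>0$. Put $a=g_0-g_1$ and $r=\min\{m,\lfloor a/b\rfloor+1\}$. By induction, $g_{j+1}-g_j\le-a+jb\le0$ for $j<r$. Summing gives $0\le g_r\le g_0-ra/2$. If $r=m$, then $a^2\le g_0a\le2g_0^2/m$. Otherwise $r\ge a/b$, and so $a^2\le2g_0b$. ∎

For the next two lemmas, let $h_1,\dots,h_m$ be integers with $\sum|h_j|\le U$, where $U\ge2$. Let $\xi=\sum_js_jh_j$, with independent uniform signs $s_j$. Write $\xi=\eta-\eta'$, where
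$$\eta=\sum_{s_j=1}h_j,\qquad\eta'=\sum_{s_j=-1}h_j.$$
These two variables have the same law $\mu$. It is supported on at most $U+1$ consecutive integers.

**Lemma 6.** Let $d:\mathbb Z\to[0,\infty)$ be even and subadditive, with $d(0)=0$. If $\sum_jd(h_j)^2\le\sigma$, then $\mathbb E\,d(\xi)\le\sqrt{2\sigma\ln(U+1)}$.

*Proof.* Let $z$ be a most likely value of $\eta$, and put $Y=d(\eta-z)$. Flipping $s_j$ changes $Y$ by at most $d(h_j)$. McDiarmid's inequality gives
$$\frac1{U+1}\le\Pr[Y=0]\le\exp\big(-2(\mathbb EY)^2/\sigma\big).$$
Finally $d(\xi)\le d(\eta-z)+d(\eta'-z)$, so $\mathbb E\,d(\xi)\le2\,\mathbb EY$. ∎

**Lemma 7.** Let $\mathcal F$ be a finite family of functions $\mathbb Z\to\mathbb R$, and put $D(h)=\max_{f\in\mathcal F}\|\Delta_h^2f\|_\infty$. Suppose $\sum_jD(h_j)\le\sigma$ and $\|f\|_\infty\le U\sigma$ for all $f\in\mathcal F$. Then
$$\mathbb E\,D(\xi)\le\Lambda\sigma,\qquad\text{and hence}\qquad D(h_1+\dots+h_m)\le2^m\Lambda\sigma.$$
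Here $\Lambda=O(\log^2U)$ depends only on $U$, and $\Lambda\geq1$.

*Proof.* We use the entropy method for random walks on groups [KV]. Let $\mu_t$ be the $t$-fold convolution of $\mu$, and put $e_t(h)=\|\mu_t(\cdot-h)-\mu_t\|_1$.

Let $Y=\eta_1+\dots+\eta_{t+1}$ be a sum of independent copies of $\eta$. By independence, $(t+1)I(\eta_1;Y)\le H(Y)\le\ln((t+1)U+1)$. By Pinsker's inequality,
$$\mathbb E\|\mu_t(\cdot-\eta)-\mu_{t+1}\|_1^2\le2I(\eta_1;Y).$$
The same bound holds for $\eta'$. Since $e_t(\xi)=\|\mu_t(\cdot-\eta)-\mu_t(\cdot-\eta')\|_1$, we obtain
$$\mathbb E\,e_t(\xi)^2\le\frac{8\ln((t+1)U+1)}{t+1}.\tag{2}$$

Let $\mathsf T$ be convolution with $\mu*\check\mu$, where $\check\mu(z)=\mu(-z)$. Then $\mathsf T=\prod_j(I+\frac14\Delta^2_{h_j})$. Each factor is a contraction in the supremum norm. Hence $\|f-\mathsf T^tf\|_\infty\le t\sigma/4$ for $f\in\mathcal F$.

The operator $-\Delta_h^2$ is the product of the first differences with steps $h$ and $-h$. Apply one to $\mu_t$ and the other to $\check\mu_t$. This gives
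$$\|\Delta_h^2\mathsf T^tg\|_\infty\le e_t(h)^2\|g\|_\infty\quad\text{for every bounded }g.$$

Let $t^*$ be the least power of two that is at least $U$. With $t$ ranging over $1,2,4,\dots,t^*/2$, write
$$f=(f-\mathsf Tf)+\sum_t\mathsf T^t(f-\mathsf T^tf)+\mathsf T^{t^*}f.$$
It follows that
$$D(h)\le\sigma+\sum_te_t(h)^2\,t\sigma/4+e_{t^*}(h)^2\,U\sigma.$$
Take $h=\xi$. By (2), each of these $O(\log U)$ terms has expectation $O(\sigma\log U)$. The second claim follows because all signs are positive with probability $2^{-m}$. ∎

## 3. The sketch

A quantity is *negligible* if it can be made at most $(nM)^{-C'}$, for any desired constant $C'$, by increasing constants in the construction. "With high probability" (whp) means except with negligible probability. All our union bounds are over $\mathrm{poly}(nM)$ events.

Take $L,R=\Theta(\lambda)$ with $R$ odd, and a power of two $k\le\mathrm{poly}(nM)$. Choose sets
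$$[n]=V_0\supseteq V_1\supseteq\dots\supseteq V_L,$$
keeping each element independently with probability $1/2$ at each step.

Each level $\ell$ has $2R$ rows. In row $r$, coordinate $j$ gets a random bucket $\pi_{\ell,r}(j)\in[k]$ and a random sign $s_{\ell,r}(j)$. Each bucket stores the signed sum of its coordinates in $V_\ell$. Storing this sum modulo $2nM+1$ determines its final value. The sketch has $\tilde O(k)$ bits, and an update changes $O(\lambda^2)$ counters.

Let $B_{i,\ell,r}$ be the set of $j\in V_\ell\setminus\{i\}$ with $\pi_{\ell,r}(j)=\pi_{\ell,r}(i)$. The *readings* of $i$ are
$$y_{i,\ell,r}=x_i+s_{\ell,r}(i)\sum_{j\in B_{i,\ell,r}}s_{\ell,r}(j)\,x_j\ \in[-nM,nM].$$
They are independent of which sets $V_\ell$ contain $i$. If $i\in V_\ell$, its readings at levels $0,\dots,\ell$ can be read from the sketch.

### Random bits

The *view* of $i$ consists of its own random bits and all its readings. It has $v=O(\lambda^3)$ bits. Every property of the sketch that our algorithms rely on concerns either the view of one coordinate, or the size of $I\cap V_\ell$ for a fixed set $I$.

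We use Nisan's generator [N], as Indyk did [I]. For $s\ge\log n$, it stretches $O(s\log n)$ bits to $n$ blocks of $s$ bits, each computable in time $\mathrm{poly}(s)$. It fools, with error $2^{-s}$, every width-$2^s$ branching program that reads the blocks once in order.

Give block $j$ to coordinate $j$, and fix $x$. Whether the view of $i$ equals a given string can be tested in width $2^{O(v)}$, because the string specifies which buckets to track. Summing over all strings, the law of the view changes by at most $2^{v-s}$ in total variation. The sizes $|I\cap V_\ell|$ are handled in the same way.

Thus $s=O(\lambda^3)$ makes all these changes negligible. The seed and the update time are both $\tilde O(1)$. From now on we analyze truly random bits.

### Guesses

Decoding uses a *guess* $W$ from the set
$$\{2^jG(z):\ 1\le z\le M,\ G(z)>0,\ 0\le j\le\lceil\log_2n\rceil\}.$$
A guess is *valid* if $W\ge F$. If $F>0$, some guess lies in $[F,2F]$. Given $W$, put
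$$\tau_\ell=2^{-\ell}W,\qquad w_j=G(x_j)+W/n.$$

**Lemma 8.** Let $0<\beta<1$, and let $k$ be at least a large constant times $\lambda/\beta$. Fix a valid $W$, a coordinate $i$ and a level $\ell$. Whp over $V_\ell$, each row independently satisfies $\sum_{j\in B_{i,\ell,r}}w_j\le\beta\tau_\ell$ with probability at least $0.9$.

*Proof.* Put $\bar w_j=\min(w_j,\tau_\ell)$. Since $\sum_jw_j\le2W$, the sum of $\bar w_j$ over $V_\ell$ has mean at most $2\tau_\ell$. By the Chernoff bound, it is $O(\lambda\tau_\ell)$ whp. Given this, Markov's inequality bounds the sum over $B_{i,\ell,r}$ by $\beta\tau_\ell$ with probability at least $0.9$. Since $\beta<1$, no term of that sum was truncated. ∎

### Decoders

A *decoder of accuracy* $\varepsilon\in[0,1/4]$ computes a number $A_{i,\ell}\in[0,2\tau_\ell]$ for each guess $W$, each $1\le\ell\le L$ and each $i\in V_\ell$. Put
$$X_i=\sum_{\ell\ge1:\ i\in V_\ell}2^\ell A_{i,\ell}.$$
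For every valid $W$ and every $i$, we require:

- **(D1)** Whp, $A_{i,\ell}=0$ for all $\ell$ with $G(x_i)<\tau_\ell/2$.
- **(D2)** Up to a negligible multiple of $W$, the mean $\mathbb EX_i$ lies between $(1-\varepsilon)G(x_i)$ and $G(x_i)/(1-\varepsilon)$.

Suppose $A_{i,\ell}$ is a function of the readings of $i$ at levels at most $\ell$. Then it is defined even when $i\notin V_\ell$, and independence gives
$$\mathbb EX_i=\sum_{\ell=1}^L\mathbb EA_{i,\ell}.\tag{3}$$

**Lemma 9.** Given a decoder of accuracy $\varepsilon$, a $4\varepsilon$-sampler is obtained from $\tilde O(1)$ independent sketches. For $1/n\le\gamma\le1$, a $(2\varepsilon+\gamma)$-estimator is obtained from $\tilde O(\gamma^{-2})$ independent sketches.

*Proof.* Let $W$ be valid. At most $2^{\ell+1}$ coordinates have $G(x_i)\ge\tau_\ell/2$, so whp only $O(\lambda)$ of them lie in $V_\ell$. Every term $2^\ell A_{i,\ell}$ is at most $2W$. By (D1), whp $\sum_iX_i\le QW$, where $Q=O(\lambda^2)$.

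Reset all $X_i$ to zero when this inequality fails. Since $X_i\le2LW$ always, (D2) still holds. By Hoeffding's inequality, the average of $\sum_iX_i$ over $O(Q^2\lambda/\gamma^2)$ sketches is whp within $\gamma W/20$ of its mean.

*Choosing $W$.* Use one batch of sketches with $\gamma=1$. Whp, for all valid $W$, the average lies in $[\frac34F-\frac W{10},\frac43F+\frac W{10}]$. Scan the guesses downwards, and stop at the first whose average is at least $W/4$. If $F=0$, the scan never stops, and we report $0$. Otherwise it stops at a guess with $F\le W\le9F$.

*Estimating.* Output the average over a fresh batch. Whp its error is at most $(2\varepsilon+\gamma)F$.

*Sampling.* Take $O(Q\lambda)$ fresh sketches. Each proposes $i$ with probability $X_i/(QW)$, and proposes nothing with the remaining probability. Each makes a proposal with probability at least $1/(13Q)$, so whp one does. Output the first proposal. It equals $i$ with probability $\mathbb EX_i/\sum_j\mathbb EX_j$. Up to negligible error, this is within a factor $(1-\varepsilon)^{-2}\le1+4\varepsilon$ of $G(x_i)/F$. ∎

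For estimation to accuracy below $1/n$, storing $x$ meets the stated bounds. So it remains to construct decoders.

### Smooth layers

Define $\phi(t)=0$ on $[0,1]$, $\phi(t)=(t-1)^2/2$ on $[1,2]$, and $\phi(t)=t-3/2$ for $t\ge2$. Put
$$\Phi_\ell(t)=\tau_\ell\,\phi(t/\tau_\ell)-W\phi(t/W),\qquad\psi_\ell=\Phi_\ell-\Phi_{\ell-1}.$$
Then $\Phi_0=0$. Direct calculation gives, for $\ell\ge1$:

- **(L1)** The function $\psi_\ell$ is nondecreasing and at most $\frac32\tau_\ell$. It is at least $\tau_\ell/2$ for $t\ge2\tau_\ell$. Both $\psi_\ell(t)$ and $\Phi_\ell(t)$ are positive exactly when $t>\tau_\ell$.
- **(L2)** We have $0\le\Phi_\ell(t)\le\min\{t,\frac32W\}$. For $t\le W$, also $\Phi_\ell(t)\ge t-\frac32\tau_\ell$.
- **(L3)** The derivative $\Phi_\ell'$ is Lipschitz, lies in $[0,1]$, and vanishes on $[2W,\infty)$. Almost everywhere, $|\Phi_\ell''(t)|\le2/t$.

## 4. The perfect sampler

Let $K=K(n,6nM)$. If $K>n/16$, store $x$. Otherwise we construct a decoder of accuracy $0$ with $k=\tilde O(K)$. By Lemma 9, this proves the upper bound of Theorem 1.

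Let $\chi(z)$ equal $1$ for $|z|\le3nM$ and $0$ for $|z|\ge4nM$, and be linear in between. Define
$$f_\ell(z)=\chi(z)\,\Phi_\ell(G(z)),\qquad D(h)=\max_{0\le\ell\le L+1}\|\Delta_h^2f_\ell\|_\infty.$$
The decoder can evaluate $D$ by a loop of polynomial length. Applying Lemma 5 along an arithmetic progression, with $m\to\infty$, gives
$$\Big|\sqrt{f_\ell(v)}-\sqrt{f_\ell(v')}\Big|\le\sqrt{2D(v-v')}\qquad(v,v'\in\mathbb Z).\tag{4}$$

**Lemma 10.** For $|h|\le M$, we have $D(h)\le37K(G(h)+W/n)$.

*Proof.* Write $\Phi=\Phi_\ell$. A step of size $h$ changes $\chi$ by at most $1/n$. By (L2),
$$|\Delta_h^2f_\ell(z)|\le\chi(z)\,|\Delta_h^2(\Phi\circ G)(z)|+3W/n.$$
So assume $|z|\le4nM$. Put $g=G(z)$ and $g_\pm=G(z\pm h)$. Then
$$\Delta_h^2(\Phi\circ G)(z)=\Phi'(g)\,\Delta_h^2G(z)+\rho_++\rho_-,$$
where $\rho_\pm=\Phi(g_\pm)-\Phi(g)-\Phi'(g)(g_\pm-g)$. The first term vanishes unless $g\le2W$. By (1), its absolute value is at most $2K(G(h)+W/n)$.

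Fix a sign. Let $\overline g$ and $\underline g$ be the larger and smaller of $g$ and $g_\pm$, and put $a=\overline g-\underline g$. We may assume $a>0$. Apply Lemma 5 with $m=n$ to the values of $G$ along the progression that starts at the point with value $\overline g$ and passes through the other point. The progression stays in $[-6nM,6nM]$, so (1) gives
$$a^2/\overline g\le2K(G(h)+\overline g/n).\tag{5}$$
By (L3), $|\rho_\pm|\le\min\{a,a^2/\underline g\}\le2a^2/\overline g$. There are three cases.

- If $\overline g\le4W$, then (5) gives $|\rho_\pm|\le16K(G(h)+W/n)$.
- If $\underline g\ge2W$, then $\rho_\pm=0$.
- Otherwise $a\ge\overline g/2$. Then (5) and $K\le n/16$ give $\overline g/4\le2KG(h)+\overline g/8$. Hence $|\rho_\pm|\le\overline g\le16KG(h)$.

Adding the bounds proves the lemma. ∎

### Selecting a reading

We apply Lemma 7 to $\{f_0,\dots,f_{L+1}\}$, with $U$ a large constant power of $nM$. Then $\Lambda=O(\lambda^2)$. Put
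$$\sigma_\ell=\frac{\tau_\ell}{10^8\Lambda^3},\qquad\theta_\ell=80\Lambda^2\sigma_\ell.$$
Choose $U$ so large that $U\ge16nM$ and $U\sigma_L\ge\frac32W$. The size hypotheses of Lemma 7 then hold in every use below. Take $\beta=1/(37\cdot10^8K\Lambda^3)$ in Lemma 8, so that $k=O(K\lambda^7)$.

Fix $i$ and a valid $W$. Split the rows of each level $\ell$ into two groups of $R$. In each group, *select* the first reading $y$ such that $D(y-y')\le\theta_\ell$ for more than half of the readings $y'$ of the group. If there is none, select the first reading. Call the two selected readings $b_\ell$ and $c_\ell$.

**Lemma 11.**

(i) Given the sets $V_0,\dots,V_L$, the errors $b_\ell-x_i$ and $c_\ell-x_i$, for $0\le\ell\le L$, are independent and symmetric about $0$.

(ii) Whp the following holds for all $\ell\ge1$. If $e$ is a signed sum of at most four errors from levels $\ell-1$ and $\ell$, with repetition allowed, then $D(e)\le\tau_\ell/50$.

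*Proof.* (i) Different groups use independent buckets and signs. Flip $s_{\ell,r}(i)$ in all rows of one group. This preserves the distribution and negates all errors in the group. Since $D$ is even, the same row is selected.

(ii) Call a reading $y$ at level $\ell$ *good* if $D(y-x_i)\le10\Lambda\sigma_\ell$. If a row satisfies the bound in Lemma 8, then $\sum_{j\in B_{i,\ell,r}}D(x_j)\le\sigma_\ell$ by Lemma 10. By Lemma 7 and Markov's inequality, its reading is then good with probability at least $0.9$. So whp more than half of the readings in every group are good.

By the second claim of Lemma 7 with $m=2$, any two good readings satisfy $D(y-y')\le\theta_\ell$. Hence some reading passes the selection test. Two majorities intersect, so the selected reading $y$ has $D(y-y')\le\theta_\ell$ for some good $y'$. Its error is therefore a sum of two integers, each with $D$-value at most $\theta_\ell$.

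It follows that $e$ is a sum of at most eight integers with $D$-value at most $\theta_{\ell-1}=2\theta_\ell$. Lemma 7 gives $D(e)\le2^8\Lambda\cdot16\theta_\ell\le\tau_\ell/50$. ∎

### The estimator

For $1\le\ell\le L$, write $a=c_{\ell-1}$, $b=b_\ell$ and $c=c_\ell$. Define
$$Y_\ell=f_\ell(c)-f_{\ell-1}(a)+\tfrac12\big[f_{\ell-1}(b+a-c)-f_{\ell-1}(b-a+c)\big].\tag{6}$$
Let $A_{i,\ell}$ be $Y_\ell$ clipped to $[0,2\tau_\ell]$.

**The mean.** Condition on the sets $V_0,\dots,V_L$. By Lemma 11(i), $a-c$ is symmetric and independent of $b$. So the bracket in (6) has mean zero. The other terms telescope, and $f_0=0$. Hence
$$\sum_{\ell=1}^L\mathbb EY_\ell=\mathbb Ef_L(c_L).$$
With probability at least $1-n2^{-L}$, the set $V_L\setminus\{i\}$ is empty, and then $c_L=x_i$. By (L2), the sum equals $G(x_i)$ up to a negligible multiple of $W$.

**The range.** Expanding the second differences verifies the identity
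$$Y_\ell=(f_\ell-f_{\ell-1})(c)+\tfrac12\Delta^2_{b-c}f_{\ell-1}(a)-\tfrac12\Delta^2_{a-b}f_{\ell-1}(c).\tag{7}$$
Assume the event of Lemma 11(ii). The six points $x_i,\ a,\ b,\ c,\ b\pm(a-c)$ lie where $\chi=1$. Any two of them differ by a signed sum of at most four errors. By (7),
$$|Y_\ell-\psi_\ell(G(c))|\le\tau_\ell/50.\tag{8}$$
In particular $Y_\ell\le2\tau_\ell$. By (4), each of $\sqrt{f_\ell}$ and $\sqrt{f_{\ell+1}}$ varies by at most $\sqrt{\tau_\ell}/5$ over the six points.

We claim that $Y_\ell\ge0$, and that $Y_\ell>0$ implies $G(c)>\tau_\ell$. If $f_{\ell-1}$ vanishes at all six points, then $Y_\ell=f_\ell(c)$, and the claim follows from (L1).

Otherwise one of the points $v$ has $G(v)>2\tau_\ell$, so $f_\ell(v)\ge\tau_\ell/2$. Then
$$f_\ell(c)\ge(1/\sqrt2-1/5)^2\,\tau_\ell\ge\tau_\ell/4.$$
If $f_{\ell-1}(c)=0$, then $\psi_\ell(G(c))=f_\ell(c)\ge\tau_\ell/4$. If $f_{\ell-1}(c)>0$, then $\psi_\ell(G(c))\ge\tau_\ell/2$ by (L1). In both cases $G(c)>\tau_\ell$, and $Y_\ell>0$ by (8). This proves the claim.

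So whp no clipping occurs. Since $|Y_\ell|=O(W)$ always, clipping changes the means by a negligible multiple of $W$. With (3), this proves (D2) for $\varepsilon=0$.

**The support.** On the same event, suppose $Y_\ell>0$. Then $G(c)>\tau_\ell=2\tau_{\ell+1}$, so $f_{\ell+1}(c)\ge\tau_\ell/4$. Therefore
$$\sqrt{f_{\ell+1}(x_i)}\ge(1/2-1/5)\sqrt{\tau_\ell}>0.$$
Hence $G(x_i)>\tau_\ell/2$. This proves (D1) and completes the upper bound of Theorem 1. ∎

## 5. The upper bounds of Theorems 2 and 3

For Theorem 2, let $\kappa=\kappa_\varepsilon(n,nM)$, and define $d_W$ with steps of size at most $nM$. For Theorem 3, let $\kappa=\kappa_*(n,M)$, and use steps of size at most $M$.

In both cases $d_{\tau_\ell}(x_j)^2\le w_j/\tau_\ell$. Take $\beta$ in Lemma 8 to be a small constant times $1/(\kappa\lambda)$, so that $k=\tilde O(\kappa)$. Apply Lemma 6, Markov's inequality and the Chernoff bound. Whp, for all valid $W$ and all $i,\ell$, more than half of the first $R$ readings $y$ of $i$ at level $\ell$ satisfy
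$$d_{\tau_\ell}(y-x_i)\le\frac1{4\sqrt\kappa}.\tag{9}$$

**One pass.** Put $A_{i,\ell}=\operatorname{median}_{r\le R}\psi_\ell(G(y_{i,\ell,r}))$. We claim that every reading satisfying (9) has
$$\psi_\ell\big((1-\varepsilon)G(x_i)\big)\le\psi_\ell(G(y))\le\psi_\ell\big(G(x_i)/(1-\varepsilon)\big).\tag{10}$$

Let $g=\max\{G(y),G(x_i)\}$. If $g\le\tau_\ell$, the left and middle terms vanish. Otherwise
$$d_g(y-x_i)\le d_{\tau_\ell}(y-x_i)<\kappa^{-1/2}.$$
The definition of $\kappa_\varepsilon$ then forces $\min\{G(y),G(x_i)\}\ge(1-\varepsilon)g$. Monotonicity of $\psi_\ell$ gives (10).

So whp $A_{i,\ell}$ obeys the two bounds in (10). The upper bound gives (D1). Summing over $\ell$ and using (3) and (L2) gives (D2). Lemma 9 proves the upper bounds of Theorem 2. ∎

**Two passes.** If $\kappa>n/32$, store $x$. Otherwise build the sketch in the first pass. A guess $W$ *flags* a coordinate $i\in V_\ell$ at level $\ell$ if
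$$\operatorname{median}_{r\le R}\,d_{\tau_\ell}(y_{i,\ell,r})\ge\frac1{2\sqrt\kappa}.$$
These path lengths can be computed with $\tilde O(1)$ registers by Savitch's recursive halving. For valid $W$, (9) has two consequences.

- If $G(x_i)>\tau_\ell$, then $d_{\tau_\ell}(x_i)\ge d_{G(x_i)}(x_i)\ge\kappa^{-1/2}$. So $i$ is flagged.
- If $i$ is flagged, then $G(x_i)/\tau_\ell+1/n\ge d_{\tau_\ell}(x_i)^2\ge1/(16\kappa)$. So $G(x_i)$ is positive and at least $2^{-\ell}F/(32\kappa)$.

At most $32\kappa2^\ell$ coordinates satisfy the last condition, which does not involve $W$. Hence whp all valid guesses together flag at most $N_0=O(L(\kappa+\lambda))$ coordinates.

Scan the guesses downwards and keep the first $N_0$ distinct flagged coordinates. Count them exactly in the second pass. Put $A_{i,\ell}=\psi_\ell(G(x_i))$ for kept coordinates, and $A_{i,\ell}=0$ for the others.

The valid guesses come first in the scan. So whp $A_{i,\ell}=\psi_\ell(G(x_i))$ for every valid $W$ and every $i\in V_\ell$. By (L1) and (L2), this is a decoder of accuracy $0$. Lemma 9 proves the upper bounds of Theorem 3. ∎

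## 6. Lower bounds

### Perfect sampling

Run $\lceil\log_2n\rceil$ copies of a perfect sampler and output the first success. Let $S\ge1$ be their total space. On every stream with $F>0$, each index $i$ is now output with probability $G(x_i)/F\pm2/n$. We show that $S=\Omega(\min\{n,K(n,M)\})$.

Fix $z,h$ with $|z|+|h|\le M$. Put $g_0=G(z)$, $g_\pm=G(z\pm h)$ and $W=\max\{g_0,g_+,g_-\}$. We first prove
$$|\Delta_h^2G(z)|=O\big(S\,(G(h)+W/n)\big).\tag{11}$$
This is trivial if $W\le G(h)$. Otherwise let $N=\lfloor\min\{n-1,W/G(h)\}\rfloor\ge1$. Then $W/N\le2(G(h)+W/n)$.

Choose independent uniform $a,b\in\{0,1\}^N$ and $m\in[N]$. The stream has three parts:

1. Add $a_jh$ to each coordinate $j\le N$.
2. Subtract $b_jh$ from each coordinate $j\le N$.
3. Add $z$ to coordinate $m$, and set coordinate $n$ to one of $z,z\pm h$ that has weight $W$.

The total weight $Z$ of the coordinates in $[N]\setminus\{m\}$ lies in $[0,W]$. It is independent of $(a_m,b_m)$. Let $O$ indicate that the output is $m$, and define
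$$\Psi(g)=\mathbb E\,\frac g{g+W+Z}.$$
Then $\mathbb E[O\mid a_m,b_m]=\Psi\big(G(z+(a_m-b_m)h)\big)\pm2/n$. On $[0,W]$ we have $\Psi'\ge1/(9W)$ and $|\Psi''|\le2/W^2$.

Let $\Pi$ consist of the algorithm's coins and its states after parts 1 and 2. Given $\Pi$, the vectors $a$ and $b$ are independent. Also $O$ is a function of $(\Pi,m)$.

Put $\alpha_j=\mathbb E[(-1)^{a_j}\mid\Pi]$ and $\beta_j=\mathbb E[(-1)^{b_j}\mid\Pi]$. Measuring information in bits, Pinsker's inequality gives
$$\sum_j\mathbb E\alpha_j^2\le2\ln2\cdot I(a;\Pi)\le3S.$$
So $\mathbb E\alpha_m^2\le\theta$, where $\theta=3S/N$. Likewise $\mathbb E\beta_m^2\le\theta$. Conditional independence and Cauchy–Schwarz give
$$\big|\mathbb E[(-1)^{a_m+b_m}O]\big|\le\theta,\qquad\big|\mathbb E[(-1)^{a_m}\mathbf 1_{b_m=0}\,O]\big|\le\sqrt\theta.$$
The second bound also holds with $a$ and $b$ exchanged. Since $2/n\le\min\{1,\theta\}$, we conclude that
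$$|\Psi(g_+)+\Psi(g_-)-2\Psi(g_0)|\le8\theta,\qquad|\Psi(g_\pm)-\Psi(g_0)|\le8\sqrt\theta.$$
The second inequality gives $|g_\pm-g_0|\le72W\sqrt\theta$. Taylor expansion of $\Psi$ at $g_0$ in the first then gives
$$\frac{|\Delta_h^2G(z)|}{9W}\le8\theta+\frac{(g_+-g_0)^2+(g_--g_0)^2}{W^2}=O(\theta).$$
This proves (11).

Finally, $W\le2G(z)+|\Delta_h^2G(z)|$. If $S$ is at most a small constant times $n$, substituting this in (11) and rearranging gives (1) with $K=O(S)$. This completes the proof of Theorem 1. ∎

### Estimation and approximate sampling

We use a weighted form of the information-complexity argument for multiparty disjointness [BJKS, J].

For Theorem 2, let $q=1$ and take $u,v$ attaining $\kappa_\varepsilon(n,M)$. For Theorem 3, take $u$ attaining $\kappa_*(n,M)$, with $v=0$ and $\varepsilon=1/4$. Let $W=G(u)$, and let $u-v=h_1+\dots+h_t$ be an optimal representation. Put
$$\omega_j=G(h_j)/W+1/n,\qquad d=\sum_j\sqrt{\omega_j}.$$
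We must prove a lower bound of $\Omega(\varepsilon^2/(qd^2))$ bits. We may assume $d\le\varepsilon/1000$, since otherwise this is trivial.

Set $N_j=\lfloor1/(2d\sqrt{\omega_j})\rfloor$, which is at least $1/(4d\sqrt{\omega_j})$. Put $N=\sum_jN_j$. Then
$$\sum_j1/N_j\le4d^2,\qquad\sum_jN_j\omega_j\le1/2,\qquad N\le n/2.\tag{12}$$

**The streams.** Independently for each $m\in[N]$, choose a fair bit $B_m$ and an owner $J_m$, with $\Pr[J_m=j]=N_j/N$. The stream first sets $x_n=u$. Then, for $j=1,\dots,t$, player $j$ adds $h_j$ to every coordinate $m$ with $J_m=j$ and $B_m=1$.

Consider any $q$-pass algorithm with $S$ bits. Let $\Pi$ be the list of its states after each player's segment in each pass.

For $m\in[N]$ and $A\subseteq[t]$, modify the stream so that exactly the players in $A$ update coordinate $m$. Let $P^m_A$ be the resulting law of $(\text{coins},J_{-m},\Pi)$, where $J_{-m}$ lists the other owners. Write $\mathrm{Hel}^2(P,P')=\frac12\|\sqrt P-\sqrt{P'}\|_2^2$.

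**One player.** In the unmodified stream, condition on the coins and on $J$. The players' inputs are independent, and they remain independent given any prefix of $\Pi$. So only player $j$'s own $q$ states carry information about that player's input, at most $qS$ bits in total.

For a fair bit $B$, the information $I(B;Y)$ is at least the squared Hellinger distance between the two conditional laws of $Y$ [BJKS]. Superadditivity of information over the independent coordinates therefore gives
$$\sum_m\frac{N_j}N\,\mathrm{Hel}^2(P^m_\emptyset,P^m_{\{j\}})\le qS.$$
Divide by $N_j$, sum over $j$ and use (12). Some $m$ then satisfies
$$\sum_j\mathrm{Hel}^2(P^m_\emptyset,P^m_{\{j\}})\le4qSd^2.\tag{13}$$
Fix this $m$ and drop the superscript.

**All players.** We recall Jayram's argument [J]. Given the coins and $J_{-m}$, the probability of a transcript factors over the players. So for disjoint $A,A'$,
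$$\mathrm{Hel}^2(P_A,P_{A'})=\mathrm{Hel}^2(P_\emptyset,P_{A\cup A'}).$$
Any $r$ vectors in a Hilbert space satisfy $\sum_{j<j'}\|v_j-v_{j'}\|^2\le r\sum_j\|v_j\|^2$. Hence, for disjoint sets $A_1,\dots,A_r$,
$$\sum_{j<j'}\mathrm{Hel}^2(P_\emptyset,P_{A_j\cup A_{j'}})\le r\sum_j\mathrm{Hel}^2(P_\emptyset,P_{A_j}).$$
For even $r$, average over perfect matchings. It follows that the sets can be merged in pairs while multiplying $\sum_j\mathrm{Hel}^2(P_\emptyset,P_{A_j})$ by at most $r/(r-1)$.

Start from the singletons, padded with empty sets to a power of two, and merge repeatedly. Since $\prod_{i\ge1}(1-2^{-i})^{-1}<4$, (13) yields
$$\mathrm{Hel}^2(P_\emptyset,P_{[t]})\le16qSd^2.\tag{14}$$

**Distinguishing the two cases.** In the one-pass setting, append an update adding $v$ to coordinate $m$. This only post-processes the last state. In the multi-pass setting $v=0$, and nothing is appended. Now $x_m=v$ under $P_\emptyset$, and $x_m=u$ under $P_{[t]}$.

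We have $F=W+G(x_m)+Z$, where $Z$ is the weight of the remaining coordinates. The law of $Z$ is the same in both cases. By (12) and $\omega_j\le d^2$,
$$\mathbb EZ\le W/2,\qquad\operatorname{Var}Z\le W^2d^2/2.$$
So with probability at least $0.99$, we have $|Z-\mathbb EZ|\le\varepsilon W/100$, and then $F\le3W$.

On this event, a correct $(\varepsilon/10)$-estimate determines $G(x_m)$ to within $0.31\varepsilon W$. The two possible values of $G(x_m)$ differ by more than $\varepsilon W$. So an estimator distinguishes the cases with constant advantage. By (14), $S=\Omega(1/(qd^2))$.

For an $(\varepsilon/10)$-sampler, consider $\Pr[\text{output }n]-\Pr[\text{output }m]$ on a fixed stream, conditioned on not failing. On the same event, this is at most $\varepsilon/10+2/n$ if $x_m=u$. It is at least $\varepsilon/4-2/n$ if $x_m=v$. Since $1/n\le d^2\le10^{-6}\varepsilon^2$, running $O(\varepsilon^{-2})$ independent copies distinguishes the cases. Applying (14) to the combined algorithm gives $S=\Omega(\varepsilon^2/(qd^2))$.

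This completes the proofs of Theorems 2 and 3. ∎

## 7. The zero-one laws and examples

**Proof of Corollary 4.** Each stated inequality bounds the corresponding parameter $K$, $\kappa_\varepsilon$ or $\kappa_*$. So each is sufficient.

For necessity in (a), put $M=2+|z|+|h|$. For all $n$ at least a large constant power of $M$, Theorem 1 gives $K(n,M)\le\mathrm{polylog}(nM)$. If $G(h)>0$, choose such an $n=M^{O(1)}$ with $G(z)/n\le G(h)$ and apply (1). If $G(h)=0$, let $n\to\infty$ in (1).

For (b) and (c), reorder the $h_j$ so that all partial sums lie in $[-2M,2M]$. This is done by taking a step toward zero whenever one is available. Delete the steps between equal partial sums. At most $4M$ steps remain, so
$$d_{G(u)}\Big(\sum_jh_j\Big)\le\sum_j\sqrt{G(h_j)/G(u)}+4M/\sqrt n.$$
By tractability and Theorem 2 or 3, the left side is at least $1/\mathrm{poly}(\lambda/\varepsilon)$, with $\varepsilon$ constant in (c). Take $n$ to be a large constant power of $M/\varepsilon$. The last term is then at most half of this lower bound, and the stated inequality follows. ∎

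**Subadditive functions.** Here $|G(z\pm h)-G(z)|\le G(h)$, so $K\le2$. This includes the nearly periodic example of [BCWY], in which $G(z)$ is the reciprocal of the largest power of two dividing $z$.

**Lévy–Khintchine exponents.** Let $G(z)=az^2+\int(1-\cos\theta z)\,d\nu(\theta)$ with $a\ge0$ and $\nu\ge0$. Then
$$\Delta_h^2G(z)=2ah^2+2\int\cos(\theta z)(1-\cos\theta h)\,d\nu(\theta),$$
so $K\le2$. This includes $|z|^p$ for $0<p\le2$.

**Huber and Tukey losses.** For $|h|$ below the threshold, $|\Delta_h^2G|=O(h^2)=O(G(h))$ in the usual normalization. For larger $|h|$, we have $|G(z\pm h)-G(z)|=O(G(h))$. So $K=O(1)$, uniformly in the threshold.

**Powers $p>2$.** Here $|\Delta_h^2G(z)|=\Theta(h^2(|z|+|h|)^{p-2})$. The weighted AM–GM inequality gives $K=O(n^{1-2/p})$. Taking $h=1$ and $z=\lfloor n^{1/p}\rfloor$ shows that this is tight.

**Capped powers.** Let $G(z)=\min(|z|^p,T)$, where $p>1$ and $T=a^p$ for an integer $1\le a\le M/2$. Consider the ratio $|\Delta_h^2G(z)|/(G(h)+G(z)/n)$ for $h\ne0$.

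- If $|h|\ge a/4$, the ratio is $O(1)$.
- If $|h|<a/4$ and $|z|<a/2$, the cap is inactive. The ratio is $O(1+\min\{n,T\}^{1-2/p})$.
- Otherwise the Lipschitz bound on $G$ makes the ratio $O\big(a^{p-1}|h|/(|h|^p+T/n)\big)$. This is $O(\min\{n,T\}^{1-1/p})$.

At $z=a$ and $h=\lceil an^{-1/p}\rceil$, the ratio is at least $\frac12(a/h)^{p-1}$. Hence $K=\Theta(\min\{n,T\}^{1-1/p})$.

**The separation.** For $G(z)=\min(z^2,T)$, the function $\sqrt G$ is subadditive. So $G(v)<(1-\varepsilon)G(u)$ implies
$$d_{G(u)}(u-v)\ge1-\sqrt{1-\varepsilon}\ge\varepsilon/2.$$
Thus $\kappa_\varepsilon\le4/\varepsilon^2$, and approximate sampling takes $\tilde O(\varepsilon^{-2})$ bits. When $T=n$ is a square, perfect sampling takes $\tilde\Theta(\sqrt n)$ bits.
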